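# Conjugacy reduces to orbit equivalence for every nonamenable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be any countable nonamenable group. We show that conjugacy of arbitrary probability measure preserving actions of arbitrary countable groups is Borel reducible to orbit equivalence of free mixing Γ-actions. The same map is a reduction to conjugacy, to stable orbit equivalence, and to (stable) von Neumann equivalence. In particular, isomorphism of countable structures reduces to each of these relations, and conjugacy has the same Borel complexity for all nonamenable groups. For infinite groups with property (T) we also prove the reverse reduction, so that orbit equivalence and conjugacy are Borel bireducible.

## 1. Introduction

Let $Y=[0,1]$ with Lebesgue measure. For a countable group Γ, let $\mathrm{Act}(\Gamma)$ be the Polish space of probability measure preserving (pmp) Γ-actions on $Y$. Let $\mathrm{FE}(\Gamma)$ and $\mathrm{FM}(\Gamma)$ be the Borel sets of free ergodic and of free mixing actions.

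Two free ergodic actions are *stably orbit equivalent* if their orbit relations have isomorphic restrictions to sets of positive measure. They are *von Neumann equivalent* if their crossed product factors are isomorphic, and *stably von Neumann equivalent* if these factors have isomorphic nonzero corners. We write $\le_B$ for Borel reducibility.

Let $E_{\rm mp}$ be conjugacy on $\mathrm{Act}(\mathbb F_\infty)$. Every countable group is a quotient of $\mathbb F_\infty$, so conjugacy of the pmp actions of any countable group reduces to $E_{\rm mp}$.

### Previous results

* Törnquist [Tö] reduced isomorphism of countable abelian groups to orbit equivalence, and to conjugacy, on $\mathrm{FE}(\Gamma)$ when Γ has relative property (T) over an infinite subgroup. These relations are therefore complete analytic sets. By Paolini–Shelah [PS], isomorphism of countable graphs also reduces to them.
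* For every nonamenable Γ, Epstein, Ioana, Kechris and Tsankov [IKT, Theorem 5] reduced $E_0$ to orbit equivalence on $\mathrm{FM}(\Gamma)$. They also showed that this relation is not classifiable by countable structures.
* For a class of groups including the nonabelian free groups, Epstein and Törnquist [ET] reduced isomorphism of torsion-free abelian groups to conjugacy. For orbit and von Neumann equivalence they obtained maps that are countable-to-one on classes, and deduced that these relations are not Borel.
* Gardella and Lupini [GLu] proved, for every nonamenable Γ, that conjugacy, (stable) orbit equivalence and (stable) von Neumann equivalence of free weakly mixing actions are not Borel.

### New results

**Theorem A.** *Let Γ be a countable nonamenable group. There is a continuous map $\Phi:\mathrm{Act}(\mathbb F_\infty)\to\mathrm{FM}(\Gamma)$ such that the following are equivalent for all $a,b$:*

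1. *$a$ and $b$ are conjugate;*
2. *$\Phi(a)$ and $\Phi(b)$ are conjugate;*
3. *$\Phi(a)$ and $\Phi(b)$ are stably orbit equivalent;*
4. *$\Phi(a)$ and $\Phi(b)$ are stably von Neumann equivalent.*

**Corollary B.** *Let Γ be a countable nonamenable group.*

1. *$E_{\rm mp}$ is Borel reducible to each of conjugacy, (stable) orbit equivalence and (stable) von Neumann equivalence on $\mathrm{FM}(\Gamma)$. Hence so are isomorphism of countable graphs and isomorphism of measure preserving transformations.*
2. *Conjugacy on $\mathrm{FM}(\Gamma)$ is Borel bireducible with $E_{\rm mp}$. Its complexity thus does not depend on Γ.*

Indeed, all these relations lie between conjugacy and stable von Neumann equivalence, and graph isomorphism reduces to $E_{\rm mp}$ by [Tö] and [PS].

**Theorem C.** *If Γ is a countably infinite group with property (T), then orbit equivalence on $\mathrm{FE}(\Gamma)$, and on $\mathrm{FM}(\Gamma)$, is Borel bireducible with $E_{\rm mp}$.*

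Theorem A replaces non-Borelness by an actual reduction, for all nonamenable groups and within the mixing actions. I know of no earlier reduction of graph isomorphism to orbit equivalence even for $\Gamma=\mathbb F_2$. The lower bound is also strictly higher than Törnquist's for the groups he treats, since $E_{\rm mp}$ is not classifiable by countable structures [IKT]. Nonamenability is necessary, by the theorem of Dye and Ornstein–Weiss. We do not decide whether Theorem C holds without property (T).

### Method and credits

We use Epstein's co-induction [Ep] from a Gaboriau–Lyons subrelation [GLy]. Following Gaboriau–Popa [GP] and Ioana [Io2], we give this subrelation a rigid torus factor that separates the points of each orbit. We call such a structure a *frame*. As in [ET], the information is stored in the ergodic components of a kernel.

Separability arguments going back to Connes, Popa and Hjorth [Hj] show that an orbit relation has only countably many frames up to equivalence. This alone gives only countable-to-one maps. The new point is to remove that ambiguity. First, a version of Popa's malleability argument [Po3, Fu] moves the relevant frame down to a fixed base action. Second, a generic cocycle, chosen once for that base, distinguishes the standard frame from the others.

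We discard null sets without comment. We use repeatedly that a measurable injection whose graph lies in a measure preserving countable equivalence relation preserves the measure.

## 2. The base action

Fix a nonamenable Γ. Fix a rank two Schottky group $F=\langle s,t\rangle\le \mathrm{SL}_2(\mathbb Z)$, so that $F$ is free and its nontrivial elements are hyperbolic. Let $T=\mathbb R^2/\mathbb Z^2$, with Haar measure λ. Then $F$ acts essentially freely on $T$, and freely on $\widehat T\setminus\{1\}$. We use two known results.

**(I)** The pair $(\widehat T\rtimes F,\widehat T)$ has relative property (T). This holds for every nonamenable subgroup of $\mathrm{SL}_2(\mathbb Z)$ [Bu].

Call $(X,\mu)$ a *base* if it carries a free mixing pmp Γ-action and a free $F$-action such that $Fx\subseteq\Gamma x$ and
$$\mu\{x:\gamma x\in Fx\}\longrightarrow0\qquad(\gamma\to\infty).\tag{2.1}$$

**(II)** There is a base $X_\flat$ on which $s$ acts ergodically. Indeed, [IKT, Theorem 4] gives a base on which $F$ is ergodic. By [CM, Proposition 1.4], its $F$-orbit relation contains the orbits of a free $F$-action with $s$ ergodic. Condition (2.1) passes to this action.

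### Co-induction

Let $X$ be a base and $c:F\times X\to\Delta$ a cocycle into a countable group. Let $W$ be a pmp Δ-space. Put
$$X(c,W)=\{(x,f):\ x\in X,\ f:\Gamma x\to W,\ f(gy)=c(g,y)f(y)\text{ for }g\in F,\ y\in\Gamma x\}.$$
Given $x$, we let the values of $f$ at representatives of the distinct $F$-orbits in $\Gamma x$ be independent, each with the law of $W$. The resulting law of $f$ does not depend on the representatives. Hence
$$\gamma(x,f)=(\gamma x,f),\qquad g(x,f)=(gx,f)$$
define pmp actions of Γ and $F$.

By (2.1) and Borel–Cantelli, almost every Γ-orbit contains infinitely many $F$-orbits. A measurable choice of representatives therefore identifies $X(c,W)$ with $X\times W^{\mathbb N}$.

**Lemma 2.1** (cf. [IKT, Theorem 2]). *$X(c,W)$ is a base.*

*Proof.* Only mixing needs proof. It suffices to test bounded functions $\xi,\xi'$ that depend only on $x$ and $f|_{Dx}$, where $D\subset\Gamma$ is finite. By (2.1), the probability that some $F$-orbit meets both $Dx$ and $D\gamma x$ tends to $0$ as $\gamma\to\infty$. For all other $x$, the functions $\xi(x,f)$ and $\xi'(\gamma x,f)$ are conditionally independent given $x$. Now apply mixing of $X$ to the conditional expectations of ξ and ξ′. ∎

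Let $X_\sharp=X_\flat(\iota,T)$, where $\iota(g,x)=g$. Let $B=\mathbb R^\Gamma$ be the Bernoulli shift with standard Gaussian coordinates. Our fixed base is
$$X_0=X_\sharp\times B,$$
with the diagonal Γ-action and the lifted $F$-action. Define $\pi_0:X_0\to T$ by $\pi_0((x,f),\omega)=f(x)$. We also write $\pi_0$ for its pullback to any extension of $X_0$.

**Lemma 2.2.** *The map $\pi_0$ is $F$-equivariant, has law λ, and is injective on almost every Γ-orbit. The transformation $s$ is ergodic on $X_0$.*

*Proof.* The first two assertions are clear. Values of $f$ in one $F$-orbit are distinct by essential freeness on $T$. Values in different $F$-orbits are independent with nonatomic law. This gives injectivity.

For ergodicity, fix a transversal for the free action of $F$ on $\widehat T\setminus\{1\}$. The fibre of $X_\sharp$ over $x\in X_\flat$ is a compact group. Each of its characters is uniquely a finite product $\prod_j\chi_j(f(y_j))$, with the $\chi_j$ in the transversal and the $y_j\in\Gamma x$ in distinct $F$-orbits.

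Regard $\omega\in B$ as the function $\gamma x\mapsto(\gamma\omega)(e)$ on $\Gamma x$. Multiplying the characters by products of Hermite polynomials in the values of ω gives an orthonormal basis for the $L^2$-space of the fibre of $X_0$ over $x$. This basis depends only on $\Gamma x$. Each nonconstant basis vector has a nonempty finite support in $\Gamma x$.

Let $\xi\in L^2(X_0)$ be $s$-invariant and let $\varepsilon>0$. Let $J(x)$ be the union of the supports of the basis vectors whose coefficient in ξ at $x$ exceeds ε in modulus. Then $J(x)$ is finite and $J(sx)=J(x)$.

Suppose $J$ is nonempty with positive probability. Then for some finite $D\subset\Gamma$, the set $\{x:J(x)\cap Dx\ne\emptyset\}$ has positive measure. By Poincaré recurrence, almost every $x$ in this set has $s^nx\in D^{-1}J(x)$ for infinitely many $n$. This contradicts freeness. So ξ is a function on $X_\flat$, and is constant by (II). ∎

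## 3. Frames

Let $X$ be a free ergodic pmp Γ-space. Give $X^*=X\times\mathbb Z$ the product of the measure on $X$ and counting measure. Let $R^*$ be the orbit relation of $\Gamma\times\mathbb Z$ on $X^*$. By ergodicity, a stable orbit equivalence between two such spaces extends to a measure-scaling isomorphism of their relations $R^*$.

**Definition.** A *frame on $X$* is a triple $\mathfrak f=(U,\beta,\pi)$ such that:

* $U\subset X^*$ has finite positive measure, and ν denotes its normalized measure;
* β is an ergodic action of $F$ on $U$ whose orbits lie in $R^*$-classes;
* $\pi:U\to T$ is $F$-equivariant, sends ν to λ, and is injective on each class of $R^*|U$.

The action β is then free. The frame is *good* if $\beta_s$ is ergodic. Measure-scaling isomorphisms of the relations $R^*$ carry frames to frames. By Lemma 2.2, $X_0$ has a good *standard frame* $\mathfrak s_0=(X_0\times\{0\},F,\pi_0)$.

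For $x\in X$ put
$$C_{\mathfrak f}(x)=\pi\big(U\cap[(x,0)]_{R^*}\big).$$
This is a countable $F$-invariant subset of $T$. Two frames are *equivalent*, written $\mathfrak f\sim\mathfrak f'$, if $C_{\mathfrak f}=C_{\mathfrak f'}$ almost everywhere. In that case, matching the points of a class that have the same torus value gives a measure preserving $F$-equivariant bijection $U\to U'$ carrying π to π′.

Give $R^*$ its usual measure, obtained by integrating counting measure on the classes. Then
$$\{(u,u')\in R^*\cap(U\times U'):\pi u=\pi'u'\}\text{ is non-null}\quad\Longrightarrow\quad\mathfrak f\sim\mathfrak f'.\tag{3.1}$$
Indeed, both projections of this set are $F$-invariant, hence conull in $U$ and $U'$ respectively.

Encode a frame by a function $X^*\to\{*\}\sqcup\big(T\times(\Gamma\times\mathbb Z)^2\big)$. Off $U$ its value is $*$. At $u\in U$ it records $\pi u$ and the group elements carrying $u$ to $\beta_su$ and $\beta_tu$. Fix a compatible metric on the target, bounded by $1$, in which distinct connected components are at distance $1$. Integrating the distance between codes makes the set of frames a separable metric space.

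**Lemma 3.1.** *Equivalence classes of frames are open. In particular there are only countably many.*

*Proof.* Suppose $\mathfrak f_n=(U_n,\beta^n,\pi_n)$ converges to $\mathfrak f=(U,\beta,\pi)$. On $L^2(R^*\cap(U\times U_n))$, let $F$ act through $\beta\times\beta^n$, and let $\chi\in\widehat T$ act by multiplication by $\chi(\pi u-\pi_nu')$. Since $(u,u')\mapsto\pi u-\pi_nu'$ is equivariant, this is a unitary representation of $\widehat T\rtimes F$.

The normalized indicators of the diagonals of $U\cap U_n$ are asymptotically invariant under $s$, $t$ and each χ. By (I), for large $n$ there is a nonzero $\widehat T$-invariant vector. It is supported on $\{\pi u=\pi_nu'\}$, so (3.1) applies. ∎

If $p:X'\to X$ is a factor map of free ergodic Γ-spaces, then $p$ is bijective on orbits. So a frame $\mathfrak f$ on $X$ has a pullback $p^*\mathfrak f$, which satisfies all the frame axioms except possibly ergodicity.

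## 4. The actions

Let $G=\mathbb F_\infty$, let Σ be the group of finitely supported permutations of $\mathbb N=\{0,1,\dots\}$, and put $\Delta=G\times\Sigma$. If Ω is a pmp $G$-space, then Δ acts on $\Omega^{\mathbb N}$: the group $G$ acts diagonally and Σ permutes the coordinates.

Let $\mathcal C$ be the space of measurable cocycles $c=(\kappa,\sigma):F\times T\to\Delta$. Such a cocycle is freely determined by $c(s,\cdot)$ and $c(t,\cdot)$. Thus $\mathcal C$ is complete for the metric
$$d(c,c')=\sum_{r\in\{s,t\}}\lambda\{z:c(r,z)\ne c'(r,z)\}.$$
We view $c$ as a cocycle on $X_0$ through $\pi_0$.

For $a\in\mathrm{Act}(G)$, let $W_a$ be the Δ-space $Y^{\mathbb N}$ built from $a$. Define $\Phi(a)$ to be the Γ-action on
$$X_a=X_0(c,W_a).$$
The cocycle $c$ will be chosen in §5, independently of $a$. By Lemma 2.1, $\Phi(a)$ is free and mixing.

In the coordinates $X_a=X_0\times Y^{\mathbb N\times\mathbb N}$, each γ permutes the $Y$-coordinates and applies transformations $a(k)$, $k\in G$, to them. The permutation and the elements $k$ depend measurably on $x\in X_0$, and do not depend on $a$. Testing on product functions and using dominated convergence shows that Φ is continuous. Here we identify this fixed probability space with $Y$ once and for all.

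A conjugacy from $a$ to $b$, applied in every coordinate, conjugates $\Phi(a)$ to $\Phi(b)$. So (1)⇒(2)⇒(3)⇒(4) in Theorem A.

### Sites and anchors

For $x\in X_0$, let $F$ act on $\Gamma x\times\mathbb N$ by
$$g(y,n)=(gy,\sigma(g,\pi_0y)n).$$
Its orbits $[y,n]$ are called *sites*. The set $I_x$ of sites depends only on $\Gamma x$.

A point $f$ in the fibre of $X_0(c,\Omega^{\mathbb N})$ over $x$ is a function $\Gamma x\times\mathbb N\to\Omega$, which we call an *Ω-configuration*. Its restriction to a site is determined by its value at any one point of the site. Its restrictions to distinct sites are independent.

Let $X$ be an ergodic pmp Γ-extension of $X_0$, and write $\bar u\in X_0$ for the projection of $u\in X^*$. Let $U\subset X^*$ have finite measure and let $S\subseteq R^*|U$ be a subequivalence relation. An *anchor* of $S$ is a measurable assignment of finite sets $J(u)\subset I_{\bar u}$ such that $J(u)=J(u')$ whenever $uSu'$. It is *trivial* if it is almost everywhere empty.

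**Lemma 4.1.** *Extend $U$ to $\widetilde U$ by attaching to each $u$ a random Ω-configuration $f$ over $\bar u$. Lift $S$ by relating $(u,f)$ to $(u',f)$ whenever $uSu'$. Suppose that measurable sets $A(u)\subseteq I_{\bar u}$ contain every anchor of $S$ almost everywhere. Then every invariant $\xi\in L^2(\widetilde U)$ depends only on $u$ and the restriction of $f$ to the sites in $A(u)$.*

*In particular, if $S$ is ergodic and has only trivial anchors, then its lift is ergodic.*

*Proof.* Independence of the sites gives an orthogonal decomposition $\xi(u,\cdot)=\sum_J\xi_J(u)$ over the finite sets $J\subset I_{\bar u}$. Here $\xi_J(u)$ depends only on the sites in $J$ and has mean zero in each of them. Invariance gives $\xi_J(u)=\xi_J(u')$ for $uSu'$.

For each $\varepsilon>0$, the union of the sets $J$ with $\|\xi_J(u)\|_2>\varepsilon$ is finite, so it is an anchor. Hence $\xi_J(u)=0$ unless $J\subseteq A(u)$. ∎

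## 5. Choosing the cocycle

For a frame $\mathfrak f=(U,\beta,\pi)$, define its *kernel relation*
$$K_{\mathfrak f}=\{(u,\beta_gu):u\in U,\ g\in F,\ c(g,\pi u)=e\}.$$
If $\mathfrak f$ is a frame on $X_0$, call a site $[y,n]\in I_{\bar u}$ *near* $u$ if $\pi_0y\in F\cdot\pi u$, and *far* from $u$ otherwise. This depends only on the site and on the β-orbit of $u$.

**Proposition 5.1.** *A comeager set of $c\in\mathcal C$ has the following properties.*

* **(C1)** *The function $c(t,\cdot)$ takes every value in Δ on a set of positive measure.*
* **(C2)** *For every good frame $\mathfrak f$ on $X_0$, the relation $K_{\mathfrak f}$ is ergodic.*
* **(C3)** *The orbit relation of $s$ on $X_0$ has only trivial anchors.*
* **(C4)** *For every good frame $\mathfrak f$ on $X_0$, every anchor of $K_{\mathfrak f}$ consists of near sites.*

*Proof.* Condition (C1) is a countable intersection of dense open conditions. The frames on $X_0$ do not depend on $c$, and (C2) and (C4) are invariant under equivalence of frames. By Lemma 3.1, it therefore suffices to treat one good frame $\mathfrak f=(U,\beta,\pi)$.

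Let $[F]$ be the full group of $F\curvearrowright T$. For $\varphi\in[F]$, write $\varphi z=g(z)z$ and put
$$c(\varphi,z)=c(g(z),z),\qquad \varphi_{\mathfrak f}u=\beta_{g(\pi u)}u.$$
Then $\varphi_{\mathfrak f}$ is an automorphism of $(U,\nu)$.

We use the following consequence of Rokhlin's lemma. Any measurable map from $T$ to a countable group agrees, off a set of arbitrarily small measure, with a map of the form $h(sz)h(z)^{-1}$. To see this, define $h$ recursively along a tall Rokhlin tower for $s$.

**Step 1: (C2) is a dense $G_\delta$ condition.** Take $A,A'$ in a countable dense family of measurable subsets of $U$, and a rational $\varepsilon>0$. The condition
$$\exists\varphi\in[F]:\quad \nu\{u\in A:\varphi_{\mathfrak f}u\in A',\ c(\varphi,\pi u)=e\}>\nu(A)\nu(A')-\varepsilon$$
is open in $c$. Together these conditions imply that $K_{\mathfrak f}$ is ergodic, as one sees by approximating an invariant set and its complement.

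Conversely, by [FM] the kernel relation of $c$ on $T$ is generated by a countable subgroup of $[F]$. The lift of this subgroup generates $K_{\mathfrak f}$. If $K_{\mathfrak f}$ is ergodic, the mean ergodic theorem for this group gives all the conditions. So (C2) is $G_\delta$.

For density, perturb $c(s,\cdot)$ so that $c(s,z)=h(sz)h(z)^{-1}$. Then perturb $c(t,\cdot)$ so that $h(tz)^{-1}c(t,z)h(z)$ takes every value in Δ with positive probability. Consider the skew product on $U\times\Delta$ defined by the cohomologous cocycle $h(gz)^{-1}c(g,z)h(z)$, with $z=\pi u$.

This cocycle is trivial on $s$, and $\beta_s$ is ergodic. So an invariant function depends only on the Δ-coordinate, and invariance under $t$ makes it constant. The isomorphic skew product defined by $c$ is therefore ergodic. The restriction of its orbit relation to $U\times\{e\}$ is $K_{\mathfrak f}$, which is thus ergodic.

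**Step 2: open conditions for (C3) and (C4).** Fix a nonempty finite set $D\subset\Gamma$ and $m\ge1$. Define the *window*
$$\mathrm{Win}(u)=\{[\gamma\bar u,j]:\gamma\in D,\ j<m\}.$$
Say that $(c,\varphi)$ *separates* $u$ if $c(\varphi,\pi u)=e$ and no site of $\mathrm{Win}(u)$ that is far from $u$ belongs to $\mathrm{Win}(\varphi_{\mathfrak f}u)$.

Let $O_{D,m}$ be the set of $c$ such that, for some $\varphi\in[F]$, the separated points have ν-measure greater than $2/3$. Let $O'_{D,m}$ be the set of $c$ such that, for some $L$, we have $\mathrm{Win}(x)\cap\mathrm{Win}(s^Lx)=\emptyset$ on a subset of $X_0$ of measure greater than $2/3$.

Both sets are open. Indeed, fix φ or $L$. The event at a given point is then determined by finitely many values of $c(s,\cdot)$ and $c(t,\cdot)$. For almost every point, the arguments involved avoid any prescribed null subset of $T$. So the measure of the event is continuous in $c$.

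Suppose $c$ satisfies (C2) and lies in every $O_{D,m}$. If (C4) fails, deleting the near sites from some anchor gives a nontrivial anchor $J$ consisting of far sites. By (C2), $J$ is almost everywhere nonempty. Choose $D,m$ so that $V=\{u:J(u)\subseteq\mathrm{Win}(u)\}$ has measure greater than $2/3$, and take φ witnessing $c\in O_{D,m}$. A positive measure set of points $u\in V\cap\varphi_{\mathfrak f}^{-1}V$ is separated. For these points $J(u)=J(\varphi_{\mathfrak f}u)$ lies in both windows, a contradiction.

Since $s$ is ergodic on $X_0$, the same argument shows that membership in every $O'_{D,m}$ implies (C3). It remains to prove that $O_{D,m}$ and $O'_{D,m}$ are dense.

**Step 3: preparation.** Fix $c^0\in\mathcal C$ and $0<\eta<1$. Choose $c^1=(\kappa,\sigma^1)$ within η of $c^0$ such that:

* $\kappa(s,z)=h(sz)h(z)^{-1}$ for some measurable $h:T\to G$;
* $\sigma^1(s,\cdot)$ and $\sigma^1(t,\cdot)$ take values in the symmetric group $\Sigma_M$ of $\{0,\dots,M-1\}$, for some $M\geq m$.

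Enlarge $M$, and choose ℓ, so that
$$|D|^2m^2/M<1/100,\qquad |D|^2(1-\eta)^\ell<1/100.\tag{5.1}$$

Call $n\ge1$ *bad for $u$* if $\gamma'\overline{\beta_s^nu}=g\gamma\bar u$ for some $\gamma,\gamma'\in D$ and some $g\in F$ of word length less than ℓ. The points $\beta_s^nu$ are distinct. The projection $U\to X_0$ is finite-to-one, since $U$ has finite measure. So almost every $u$ has only finitely many bad $n$. Choose $L\geq1$ so that
$$U_L=\{u:\text{no }n\ge L\text{ is bad for }u\}$$
has ν-measure greater than $99/100$.

Now let $c=(\kappa,\sigma)$ have this same κ, with σ taking values in $\Sigma_M$. The map $(z,\delta)\mapsto(sz,c(s,z)\delta)$ preserves each of the finite measure sets
$$\{(z,(h(z)k,\rho)):z\in T,\ \rho\in\Sigma_M\},\qquad k\in G.$$
These sets cover $T\times\{e\}$. So the first return map to $T\times\{e\}$ defines an element of $[F]$. Let $\varphi^c$ be its $L$-th power. Thus $\varphi^cz=s^{\tau(z)}z$, where $\tau(z)\ge L$ is the $L$-th positive integer $n$ with $c(s^n,z)=e$.

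**Step 4: independent resampling.** Fix a typical $u\in U_L$. Consider the countably many *labels* $\sigma^1(r,z)$ with $r\in\{s,t\}$ and $z\in F\cdot\pi u\cup\pi_0(\Gamma\bar u)$. Independently for each pair $(r,z)$, replace the label with probability η by a uniformly random element of $\Sigma_M$. Keep κ unchanged. The quantity $\tau(\pi u)$ and the notion of separation of $u$ make sense for the new labels. We claim
$$\mathbb P\big(\tau(\pi u)<\infty\text{ and }u\text{ is separated}\big)\ge 98/100.\tag{5.2}$$

By Poincaré recurrence, $\kappa(s^n,\pi u)=e$ for infinitely many $n>0$. At each such $n$, given the first $n-1$ labels on the forward $s$-orbit of $\pi u$, the probability that $\sigma(s^n,\pi u)=e$ is at least $\eta/M!$. Hence $\tau(\pi u)<\infty$ almost surely.

Condition on all labels over $F\cdot\pi u$. This determines $u'=\beta_s^{\tau(\pi u)}u$. Separation can fail only if there are $\gamma,\gamma'\in D$ and $g\in F$ such that
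$$\pi_0(\gamma\bar u)\notin F\cdot\pi u,\qquad g\gamma\bar u=\gamma'\bar u',$$
and $\sigma(g,\pi_0(\gamma\bar u))$ sends some $j<m$ to some $j'<m$.

For each pair $\gamma,\gamma'$ there is at most one such $g$, and its length is at least ℓ because $u\in U_L$. The permutation $\sigma(g,\pi_0(\gamma\bar u))$ is the product of the labels, or their inverses, along a reduced path in a free $F$-orbit of $T$. The edges of this path are distinct, and their labels are independent of the conditioning.

With probability at least $1-(1-\eta)^\ell$, at least one of these labels is resampled. Conditionally on that event, the product is uniform in $\Sigma_M$. So this pair $\gamma,\gamma'$ causes a failure with probability at most $(1-\eta)^\ell+m^2/M$. Summing over pairs and using (5.1) proves (5.2).

**Step 5: measurable resampling.** Take finite measurable partitions $\mathcal P_k$ of $T$ with mesh tending to $0$. Define a random cocycle $c^{(k)}$ from $c^1$ as follows. Independently for each $r\in\{s,t\}$ and $P\in\mathcal P_k$, replace $\sigma^1(r,\cdot)$ on $P$, with probability η, by a uniformly random constant in $\Sigma_M$. Then $\mathbb E\,d(c^{(k)},c^1)\le2\eta$.

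For any fixed finite set of pairs $(r,z)$, the labels of $c^{(k)}$ have exactly the joint law of Step 4 once $k$ is large. For fixed $u$ and $n$, the event "$\tau(\pi u)\le n$ and $u$ is separated" depends on finitely many labels. Letting $k\to\infty$ and then $n\to\infty$, we get
$$\liminf_k\mathbb P\big((c^{(k)},\varphi^{c^{(k)}})\text{ separates }u\big)\ge98/100\qquad\text{for a.e. }u\in U_L.$$

By Fatou's lemma, for large $k$ the expected measure of the unseparated set is less than $1/10$. Markov's inequality gives
$$\mathbb P(c^{(k)}\notin O_{D,m})\le3/10,\qquad \mathbb P\big(d(c^{(k)},c^1)>8\eta\big)\le1/4.$$
Hence $O_{D,m}$ contains a cocycle within $9\eta$ of $c^0$.

For $O'_{D,m}$, make the same choices with $\mathfrak f=\mathfrak s_0$, and use the fixed transformation $s^L$ in place of $\varphi^c$. No conditioning is then needed in Step 4, so the estimate applies to all sites, near or far. Step 5 is unchanged. ∎

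Fix $c$ as in Proposition 5.1. By (C3) and Lemmas 2.2 and 4.1, the pullback $\mathfrak s_a$ of $\mathfrak s_0$ to $X_a$ is a good frame. Let $\mathrm{ev}:X_a\to W_a$ be the map $(x,f)\mapsto f(x)$.

**Lemma 5.2.** *Let $a\in\mathrm{Act}(G)$.*

1. *The $K_{\mathfrak s_a}$-invariant functions on $X_a$ are exactly the functions of $\mathrm{ev}$.*
2. *If $\mathfrak f$ is a good frame on $X_0$ and $\mathfrak f\not\sim\mathfrak s_0$, then the lift of $K_{\mathfrak f}$ to $X_a^*$ is ergodic.*

*Proof.* (1) The map ev is invariant by the definition of co-induction. Since $\pi_0$ is injective on orbits, the sites near $x$ for $\mathfrak s_0$ are the sites $[x,n]$, $n\in\mathbb N$. By (C4) and Lemma 4.1, an invariant function has the form $\xi(x,f(x))$. The variables $x$ and $f(x)$ are independent. For almost every $w$, the function $\xi(\cdot,w)$ is therefore $K_{\mathfrak s_0}$-invariant, and so constant by (C2).

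(2) By (3.1), almost no point has a near site. Apply (C2), (C4) and Lemma 4.1. ∎

## 6. Stable orbit equivalence

Let $p:X_a\to X_0$ be the projection.

**Lemma 6.1 (Descent).** *Let $\mathfrak g=(U,\beta,\pi)$ be a good frame on $X_a$ whose β-orbit relation has only trivial anchors. Then $\mathfrak g\sim p^*\mathfrak f$ for some good frame $\mathfrak f$ on $X_0$.*

*Proof.* Let $G$ act on $\Omega=Y\times Y\times[0,1]$ by $a\times a\times\mathrm{id}$, and put $\widetilde X=X_0(c,\Omega^{\mathbb N})$. Write its points as $(x,f,f',l)$. By Lemma 4.1, the pullback $\widetilde{\mathfrak g}$ of $\mathfrak g$ under $(x,f,f',l)\mapsto(x,f)$ is ergodic. So it is a frame.

For $r\in[0,1]$, let $\alpha_r$ exchange $f$ and $f'$ on the sites where $l<r$. This is a weakly continuous path of measure preserving automorphisms of $\widetilde X$ commuting with Γ. The code of $\alpha_r^*\widetilde{\mathfrak g}$ is the code of $\widetilde{\mathfrak g}$ composed with $\alpha_r\times\mathrm{id}$. These frames therefore form a continuous path, and by Lemma 3.1 they are all equivalent. Comparing $r=0$ with $r=1$ gives
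$$C_{\mathfrak g}(x,f)=C_{\mathfrak g}(x,f')\qquad\text{for a.e. }(x,f,f').$$

Apply Fubini's theorem in the coordinates $X_a=X_0\times W_a^{\mathbb N}$, fixing a typical value of the coordinates of $f'$. We obtain a measurable family of countable sets $C(x)\subset T$ with $C_{\mathfrak g}(x,f)=C(x)$ almost everywhere. The set $C(x)$ is $F$-invariant and depends only on $\Gamma x$.

Let $z\in C(x)$. For almost every $f$, exactly one point $u\in U$ in the class of $((x,f),0)$ has $\pi u=z$. As $f$ varies, $\bar u$ is a random element of the countable set $\Gamma x$. Its law depends only on $\Gamma x$ and $z$. Let $q(x,z)$ be its most likely value, with the finitely many ties broken by a fixed Borel linear order on $X_0$.

The set $\{(x,z):z\in C(x),\ q(x,z)=x\}$ has countable sections over $X_0$. By the Lusin–Novikov theorem, we can identify it over $X_0$ with a subset $U_0$ of $X_0\times\mathbb Z$. The coordinate $z$ gives a map $\pi':U_0\to T$. By construction, π′ maps the part of $U_0$ lying over $\Gamma x$ bijectively onto $C(x)$. Transporting the $F$-action on $C(x)$ through this bijection gives an action β′ on $U_0$.

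Matching equal torus values now gives an $F$-equivariant bijection from $U$ onto the pullback of $U_0$. Its graph lies in $R^*$, so it preserves measure. It follows that $U_0$ has finite positive measure, that π′ has law λ, and that $\beta'_s$ is ergodic. Thus $\mathfrak f=(U_0,\beta',\pi')$ is as required. ∎

**Proof of (3)⇒(1) in Theorem A.** Let $\theta:X_b^*\to X_a^*$ be a measure-scaling isomorphism of the relations $R^*$.

*Claim: the $F$-orbit relation of at least one of the frames $\theta\mathfrak s_b$ and $\theta^{-1}\mathfrak s_a$ has only trivial anchors.*

Suppose both have nontrivial anchors. By ergodicity, these anchors are almost everywhere nonempty. Consider a Γ-orbit of $X_a$ and the Γ-orbit of $X_b$ corresponding to it under θ.

The anchor of $\theta^{-1}\mathfrak s_a$ assigns to each $F$-orbit on the $a$-side a nonempty finite set of sites on the $b$-side. Each such site $[y,n]$ determines an $F$-orbit on the $b$-side, namely the one lying over $Fy$. The anchor of $\theta\mathfrak s_b$ assigns to that $F$-orbit a nonempty finite set of sites on the $a$-side.

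Taking unions gives a measurable $F$-invariant family of nonempty finite sets $J(x,f)\subset I_x$ on $X_a$. Average the uniform probability measure on $J(x,f)$ over $f$. This gives an $F$-invariant family of probability measures on the sets $I_x$, $x\in X_0$. Their atoms of maximal mass form a nontrivial anchor for $s$ on $X_0$. This contradicts (C3) and proves the claim.

By symmetry, assume the claim holds for $\theta\mathfrak s_b$. Lemma 6.1 gives a good frame $\mathfrak f$ on $X_0$ with $\theta\mathfrak s_b\sim p^*\mathfrak f$. Kernel relations are preserved by θ and by equivalence of frames. By Lemma 5.2(1), $K_{\mathfrak s_b}$ is not ergodic. Lemma 5.2(2) therefore forces $\mathfrak f\sim\mathfrak s_0$, and so $\theta\mathfrak s_b\sim\mathfrak s_a$.

We obtain an $F$-equivariant isomorphism of probability spaces $\Theta:X_b\to X_a$ with $\pi_0\circ\Theta=\pi_0$. It carries $K_{\mathfrak s_b}$ onto $K_{\mathfrak s_a}$. By Lemma 5.2(1), there is a measure preserving isomorphism $\psi:W_b\to W_a$ with $\mathrm{ev}\circ\Theta=\psi\circ\mathrm{ev}$. Equivariance under $t$ gives
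$$\psi\big(c(t,\pi_0x)\,f(x)\big)=c(t,\pi_0x)\,\psi(f(x)).$$
Since $f(x)$ is independent of $x$, condition (C1) shows that ψ is Δ-equivariant.

By the Hewitt–Savage law, the functions on $Y^{\mathbb N}$ invariant under the stabilizer of $0$ in Σ are exactly the functions of coordinate $0$. So ψ induces an isomorphism between the coordinate-$0$ factors. This isomorphism conjugates $b$ to $a$. ∎

## 7. Stable von Neumann equivalence

We prove (4)⇒(3), which completes Theorem A. This is where the Gaussian factor $B$ is used. The argument follows the deformation/rigidity method of Popa [Po2] and Ioana [Io1].

We need three standard facts. Let $A$ be a Cartan subalgebra of a separable II₁ factor $M$, let $p\in A$ be a nonzero projection, and let $Q\subset pMp$ be a von Neumann subalgebra. Write $\prec_M$ for Popa's intertwining relation.

* If $Q\not\prec_MA$, there are unitaries $d_n\in Q$ with $\|E_A(xd_ny)\|_2\to0$ for all $x,y\in M$ [Po2, Theorem 2.1 and Corollary 2.3].
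* If $Q\prec_MA$, then $A=A'\cap M\prec_M Q'\cap pMp$ [Va, Lemma 3.5].
* If $N$ is a Cartan subalgebra of $pMp$ and $A\prec_MN$, then $N$ and $Ap$ are unitarily conjugate [Po1, Theorem A.1].

**Proof of (4)⇒(3).** Since $c$ depends only on $\pi_0$, we have $X_a=X'\times B$ as a Γ-space, where $X'=X_\sharp(c,W_a)$. Put $A=L^\infty(X_a)$ and $M=A\rtimes\Gamma$, with trace $\operatorname{tr}$ and canonical unitaries $u_\gamma$. After amplifying, and exchanging $a$ and $b$ if necessary, we may identify
$$L^\infty(X_b)\rtimes\Gamma=pMp$$
for a projection $p\in L^\infty(X')$.

Let $N=L^\infty(X_b)$, and let $Q\subset N$ be the algebra generated by $\pi_0:X_b\to T$. Injectivity of $\pi_0$ on orbits gives $Q'\cap pMp=N$. The characters of $T$ and the $F$-action on $X_b$ define a homomorphism $\widehat T\rtimes F\to\mathcal U(pMp)$. Here $\widehat T$ generates $Q$, while $F$ normalizes both $Q$ and $N$ and acts ergodically on $N$.

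If $Q\prec_MA$, the facts above show that $N$ is conjugate to $Ap$. The actions are then stably orbit equivalent [FM]. So assume $Q\not\prec_MA$, and take unitaries $d_n\in Q$ as above. We derive a contradiction.

Let $\widetilde M=L^\infty(X'\times B\times B)\rtimes\Gamma$, which contains $M$ through the first copy of $B$. Let $\mathcal B$ be the $L^\infty$-algebra of the second copy.

*Step 1: $Q'\cap p\widetilde Mp=N$, and the normalizer of $N$ in $p\widetilde Mp$ generates $pMp$.*

Let $k,k'\in\mathcal B$ have mean zero and depend on finitely many coordinates. Then
$$E_M(k'^*d_nk)=\sum_\gamma \operatorname{tr}(k'^*u_\gamma ku_\gamma^*)\,E_A(d_nu_\gamma^*)\,u_\gamma .$$
Only a fixed finite set of γ contributes, so this tends to $0$ in $\|\cdot\|_2$. The elements $kx$, with $k$ as above and $x\in M$, span a dense subspace of $L^2(\widetilde M)\ominus L^2(M)$. Also $\|E_M(y'^*d_ny)\|_1\le\|y'\|_2\|y\|_2$. Hence
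$$\|E_M(y_0^*d_ny_0)\|_1\to0\qquad\text{whenever }y_0\in\widetilde M\text{ and }E_M(y_0)=0.$$

Suppose $y\in p\widetilde Mp$ satisfies $d_ny=yd_n'$ for some unitaries $d_n'\in pMp$. Then $y_0=y-E_M(y)$ satisfies the same equations. So $\|E_M(y_0^*d_ny_0)\|_1=\|y_0\|_2^2$ for all $n$, and therefore $y\in M$. This applies to every element commuting with $Q$ and to every unitary normalizing $N$, which proves Step 1.

Let $(\alpha_r)_{r\in\mathbb R}$ be the automorphisms of $\widetilde M$ that rotate each pair of Gaussian coordinates by the angle $r$ and fix $L^\infty(X')\rtimes\Gamma$. In particular they fix $p$. Put
$$\mathcal V_r=\{v\in p\widetilde Mp:\ xv=v\alpha_r(x)\text{ for all }x\in Q\}.$$

*Step 2: $\mathcal V_{\pi/2}$ contains a unitary of $p\widetilde Mp$.*

Consider the representation $\xi\mapsto w\xi\alpha_r(w)^*$ of $\widehat T\rtimes F$ on $L^2(p\widetilde Mp)$. The vector $p$ is asymptotically invariant as $r\to0$. By (I) and polar decomposition, $\mathcal V_r\neq0$ for all small $r$. Fix such an $r$.

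Take a maximal partial isometry $v\in\mathcal V_r$ and put $q=vv^*$. By Step 1, $\mathcal V_r\mathcal V_r^*\subset N$. By maximality, $(p-q)\mathcal V_r(p-v^*v)=0$. Since $N$ is abelian, every $y\in\mathcal V_r$ satisfies
$$(p-q)y=(p-q)(yv^*)v=(yv^*)(p-q)v=0.$$
So $q$ is the join of the left supports of the elements of $\mathcal V_r$.

For $w\in F$ we have $w\mathcal V_r\alpha_r(w)^*=\mathcal V_r$. Hence $q\in N$ is nonzero and $F$-invariant, so $q=p$. By finiteness, $v$ is a unitary. Finally $\mathcal V_r\,\alpha_r(\mathcal V_{r'})\subset\mathcal V_{r+r'}$, and Step 2 follows by iteration.

*Step 3: the contradiction.* Let $v\in\mathcal V_{\pi/2}$ be a unitary. The automorphism $\operatorname{Ad}v\circ\alpha_{\pi/2}$ of $p\widetilde Mp$ fixes $Q$ pointwise. By Step 1 it preserves $N$, and hence also $pMp$. Since $\mathcal Bp\subset\alpha_{\pi/2}(pMp)$, we get $v\mathcal Bv^*\subset M$.

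Take unitaries $k_n\in\mathcal B$ tending weakly to $0$. For $x,x'\in M$ and $k,k'\in\mathcal B$,
$$E_M(xk\,k_n\,k'x')=\operatorname{tr}(kk_nk')\,xx'\to0.$$
Approximating $v$ and $v^*$ in $\|\cdot\|_2$ gives $\|E_M(vk_nv^*)\|_1\to0$. But each $vk_nv^*$ is a unitary of $pMp$, a contradiction. ∎

## 8. Property (T): proof of Theorem C

Let Γ be infinite with property (T). It is nonamenable, so Theorem A gives the lower bound. It remains to reduce orbit equivalence on $\mathrm{FE}(\Gamma)$ to $E_{\rm mp}$.

Hjorth [Hj] proved that each orbit equivalence class contains only countably many conjugacy classes. We first make this uniform.

**Lemma 8.1.** *There are Borel maps $a\mapsto a_n$, $n\in\mathbb N$, from $\mathrm{FE}(\Gamma)$ to itself such that $b\in\mathrm{FE}(\Gamma)$ is orbit equivalent to $a$ if and only if $b$ is conjugate to some $a_n$.*

*Proof.* Let $\mathcal L$ be the Polish space $L^0(Y,\Gamma)^\Gamma$. For $a\in\mathrm{FE}(\Gamma)$ and $w\in\mathcal L$, put $w^a(\gamma)y=a(w_\gamma(y))y$. Let $[a]$ be the full group of $a$, with its complete uniform metric.

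Let $H_a$ be the set of $w$ for which $w^a$ is an ergodic action. Since $a$ is free, $H_a$ is the space of ergodic homomorphisms $\Gamma\to[a]$. It is closed in $\mathcal L$, because $[a]$ is complete and ergodic Γ-actions have a uniform spectral gap.

The group $[a]$ acts on $H_a$ by conjugation. We recall Hjorth's argument that its orbits are relatively open. Let Γ act on the orbit relation $R_a$ by $w^a\times w'^a$. If $w'$ is close enough to $w$, property (T) gives an invariant $\xi\in L^2(R_a)$ within $1/10$ of the indicator of the diagonal. The invariant set $\{|\xi|>1/2\}$ differs from the diagonal by measure at most $4/100$. Its points that are alone in both their row and their column therefore form an invariant set of positive measure. By ergodicity, this set is the graph of an element of $[a]$ conjugating $w^a$ to $w'^a$.

So for each $a$ there are only countably many orbits $O(a,w)$, and each is closed in $\mathcal L$.

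Let $P$ be the set of pairs $(a,w)$ such that $w^a$ is a free action with the same orbits as $a$. This set is Borel. Indeed, it is defined by the conditions that, almost everywhere,
$$w_e(y)=e,\qquad w_{\gamma\gamma'}(y)=w_\gamma(w^a(\gamma')y)\,w_{\gamma'}(y),$$
and $\gamma\mapsto w_\gamma(y)$ is a bijection of Γ.

For $\gamma\in\Gamma$ and $A$ in a fixed countable dense algebra of subsets of $Y$, consider the involution exchanging $A\setminus a(\gamma)A$ with its $a(\gamma)$-image. These involutions depend in a Borel way on $a$. They generate a dense subgroup of $[a]$: periodic elements are dense by Rokhlin's lemma, each periodic element is a product of two involutions, and each involution is a limit of finite products of the given ones. It follows that $(a,w)\mapsto O(a,w)$ is a Borel map from $P$ to the Effros Borel space of nonempty closed subsets of $\mathcal L$.

The set $\{(a,O(a,w)):(a,w)\in P\}$ is thus analytic with countable sections. Such a set is contained in a Borel set with countable sections, and hence is covered by the graphs of countably many Borel maps $a\mapsto O_n(a)$ [Ke, 35.13 and 18.10]. Choose $w_n(a)\in O_n(a)$ in a Borel way [Ke, 12.13]. Put $a_n=w_n(a)^a$ if $(a,w_n(a))\in P$, and $a_n=a$ otherwise.

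Each $a_n$ has the same orbits as $a$. Conversely, any $b\in\mathrm{FE}(\Gamma)$ orbit equivalent to $a$ is conjugate to some $w^a$ with $(a,w)\in P$. For some $n$ we have $O(a,w)=O_n(a)$, and then $b$ is conjugate to $a_n$. ∎

Let $Z=Y\times\mathbb N\times\mathbb N$, with its natural infinite measure. Let $\hat a$ be the Γ-action on $Z$ that equals $a_n$ on each $Y\times\{n\}\times\{k\}$. These pieces are the atoms of its invariant σ-algebra, and every conjugacy type that occurs among them occurs infinitely often. By Lemma 8.1, $a$ and $b$ are orbit equivalent exactly when $\hat a$ and $\hat b$ are conjugate by a measure preserving automorphism of $Z$.

We return to probability measures by a Poisson suspension. Let $H$ be the countable group of bijections of $[0,\infty)$ that permute, by translations, finitely many dyadic intervals of a common length. The group $\Gamma\times H$ acts on $Z\times[0,\infty)$, with Γ acting through $\hat a$. Let $\Psi(a)$ be the induced pmp action on the Poisson point process with the product intensity measure.

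We use the Wiener–Itô chaos expansion [LP, Chapter 18]. It identifies the $L^2$-space of this process with the symmetric Fock space of $L^2(Z\times[0,\infty))$. Under this identification, $\Psi(a)$ acts by second quantization, so Ψ is Borel. The next lemma therefore completes the proof of Theorem C.

**Lemma 8.2.** *$\Psi(a)$ and $\Psi(b)$ are conjugate if and only if $\hat a$ and $\hat b$ are conjugate by a measure preserving automorphism of $Z$.*

*Proof.* The "if" direction is clear. For the converse, let $J$ be a dyadic interval, and let $\mathcal F_J$ be the σ-algebra of the process restricted to $Z\times J$. By the Hewitt–Savage law, $\mathcal F_J$ is the invariant σ-algebra of the pointwise stabilizer of $J$ in $H$. A conjugacy therefore preserves every $\mathcal F_J$.

It then preserves the space $\mathcal H$ of real mean-zero $\xi\in L^2(\mathcal F_{[0,1)})$ such that:

* $\xi=\sum_J\mathbb E(\xi\mid\mathcal F_J)$ for each partition of $[0,1)$ into dyadic intervals of equal length;
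* ξ is invariant under the elements of $H$ supported in $[0,1)$.

Conditioning on $\mathcal F_J$ restricts the $n$-th chaos kernel to $(Z\times J)^n$. So the first condition forces each kernel of order $n\ge2$ to be supported where all time coordinates agree, which is a null set. The second condition makes the first kernel independent of time. Thus
$$\mathcal H=\{I(h):h\in L^2(Z,\mathbb R)\},$$
where $I(h)$ is the compensated Poisson integral of $h\otimes1_{[0,1)}$.

The conjugacy therefore induces an orthogonal operator $V$ on $L^2(Z,\mathbb R)$ that intertwines $\hat a$ and $\hat b$. Moreover, $I(h)$ and $I(Vh)$ have the same law. We have
$$\mathbb E\,e^{irI(h)}=\exp\int_Z\big(e^{irh}-1-irh\big).$$
By uniqueness in the Lévy–Khintchine formula, $h$ and $Vh$ induce the same measure on $\mathbb R\setminus\{0\}$.

So $V$ and $V^{-1}$ send indicators of sets of finite measure to indicators. They preserve measures of intersections, because they preserve inner products. Hence $V$ is induced by a measure preserving automorphism of $Z$, and this automorphism conjugates $\hat a$ to $\hat b$. ∎
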